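\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{times}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\rk}{\operatorname{rk}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\def\leq{\leqslant}
\def\geq{\geqslant}

\begin{document}

\title{On manifolds with one apparent double point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $n$-dimensional manifold in $\p^{2n+1}$ has {\it one apparent double point} if a general point lies on exactly one of its secant lines. Such manifolds exist in every dimension. We prove that those of Picard number one have dimension less than $10^4$, and so form finitely many families. This classifies, in high dimension, the quadratic entry locus manifolds of positive secant defect whose secant variety fills the ambient space. It also gives, apart from finitely many families, the classification of local quadratic entry locus manifolds of secant defect at least three conjectured by Ionescu and Russo.
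\end{abstract}

\maketitle

\section*{Introduction}

This paper takes up the classification problems for defective manifolds raised by Ionescu and Russo in \cite{IR2, IR3}. We prove a finiteness theorem for the classical varieties that lie at the bottom of their inductive scheme, those with one apparent double point.

A non-degenerate complex projective manifold $X\subset\p^{2n+1}$ of dimension $n$ is an {\it OADP manifold} if exactly one secant line of $X$ passes through a general point of $\p^{2n+1}$. The problem of classifying them goes back to Severi, who considered surfaces. It was solved in dimension three by Ciliberto, Mella and Russo \cite{CMR}; see also \cite{CR}. Rational normal scrolls and the varieties of Edge \cite{Ed} are examples in every dimension, and they are fibered over $\p^1$. The standard examples of Picard number one are of a different kind: the twisted cubic, the fourfold linear sections of the spinor variety $S^{10}$, and four homogeneous Legendrian manifolds, of dimensions $6$, $9$, $15$ and $27$, whose varieties of lines through a point are the four Severi varieties. This suggests a dimension bound analogous to Zak's bound for Severi varieties \cite{Zak}. Our main result, Theorem~\ref{main}, provides one: {\it an OADP manifold of Picard number one has dimension less than $10^4$, and all such manifolds form finitely many families}.

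Ionescu and Russo conjecture that a local quadratic entry locus (LQEL) manifold whose Picard group is generated by the hyperplane class comes from a rational homogeneous manifold, by linear sections and isomorphic projections. They also conjecture that dual defective manifolds with cyclic Picard group are LQEL; see \cite[Conjectures 4.5 and 4.6]{IR3}. The classification theorems of Russo \cite{Ru} and Fu \cite{Fu} require the secant defect $\delta$ to be large compared with the dimension. Now, if $\delta\geq3$, a suitable linear section of the variety of lines through a general point of an LQEL manifold is an OADP manifold. We deduce the first conjecture for all $\delta\geq3$ in dimension at least $20030$, see Corollary~\ref{LQEL}. For quadratic entry locus manifolds whose secant variety fills the space, every $\delta\geq1$ is covered, see Corollary~\ref{QEL}. We do not prove the second conjecture.

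The proof compares the values of the second Chern character on several surfaces in $X$. The birational geometry of the secant lines shows that $\ch_2(T_X)$ cannot be proportional to the square of the hyperplane class when $n$ is large. In small codimension Barth's theorem would force proportionality, but it gives no information in codimension $n+1$. We replace it by an estimate, obtained from the double point cycle and the Hodge--Riemann relations: proportionality holds on every surface, up to an error $n^6/\sqrt{\deg X}$. It follows that $\deg X$ is bounded by a polynomial in $n$. On the other hand, Bogomolov's inequality and the positivity of Schur polynomials make $\deg X$ grow faster than any polynomial.

Several ingredients have earlier models. The count of exceptional divisors in Section~\ref{secant} follows Ein and Shepherd-Barron \cite{ESB}. Within the Barth--Larsen range, Fedorov \cite{Fe} recently played a computation of $\ch_2$ against the geometry of the variety of lines, in classifying manifolds with smooth dual. The probability measure on partitions in Section~\ref{prime} is a finite version of the point of view of Vershik and Kerov \cite{VK}.

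\section{Preliminaries}

\begin{enumerate}
\item[$(*)$] {\it Setting and notation}
\end{enumerate}

We work over $\mathbb C$. A manifold $X\subset\p^N$ is smooth, irreducible, projective and non-degenerate. Its dimension is $n$, its degree is $d$ and its hyperplane class is $H$. Projective spaces and bundles parametrize lines, and $\p^N=\p(V)$. We write $SX$ and $TX$ for the secant and tangent varieties. We call $X$ a {\it prime Fano manifold of index $i$} if $\Pic(X)=\Z H$ and $-K_X=iH$ with $i>0$.

Let $\widehat T\subset V\otimes\O_X$ be the bundle of tangent spaces to the affine cone over $X$, and put
\[
\nu=(V\otimes\O_X)/\widehat T=N_{X/\p^N}(-1).
\]
This bundle is spanned, so its Schur polynomials are non-negative on effective cycles \cite[Example 12.1.7]{Ful}. We have $c_1(\nu)=K_X+(n+1)H$. When $X$ has Picard number one, we define $\sigma\geq0$ by $c_1(\nu)\equiv\sigma H$.

A {\it surface in $X$} will mean a generically finite morphism $\varphi:S\to X$ from a smooth irreducible projective surface. Its degree is $\deg S=H^2\cdot S$, and its {\it slope} is
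\[
t(S)=\frac{2\ch_2(T_X)\cdot S}{\deg S}=\frac{(c_1^2-2c_2)(T_X)\cdot S}{\deg S}.
\]

\begin{enumerate}
\item[$(**)$] {\it Some known facts}
\end{enumerate}

An OADP manifold is rational and linearly normal \cite{CMR}. So if its Picard number is one, then $b_1=0$, $b_2=1$ and $\Pic(X)\simeq\Z$. The double point formula \cite[Theorem 9.3]{Ful}, applied to a general projection of an OADP manifold to $\p^{2n}$, reads
\begin{equation}\label{dpf}
d^2=2+\sum_{j=0}^n c_j(\nu)H^{n-j}.
\end{equation}

Let $X$ be a prime Fano manifold of index $i$. If $i\geq\frac{n+1}2$, then $X$ is covered by lines, by \cite{Mo1, CMSB}. Whenever $X$ is covered by lines, the lines through a general point $x$ form a smooth variety $\cL_x\subset\p^{n-1}$ of pure dimension $r=i-2$. It is irreducible and non-degenerate if $r\geq\frac{n-1}2$, see \cite{Hw} or \cite[Theorem 2.1]{IR3}.

\begin{Lemma}\label{integer}
Let $X$ be a prime Fano manifold of index $i\geq17$, covered by lines. If every surface in $X$ has slope at least $-4$, then some surface in $X$ has integral slope.
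\end{Lemma}

\begin{proof}
Let $Y$ be a component of $\cL_x$. For an irreducible curve $C\subset Y$, the universal line $S_C$ over the normalization of $C$ is a surface in $X$ of degree $\deg C$. The formula for the canonical class of $Y$ in \cite{AC} gives
\[
-K_Y\cdot C=\tfrac12\big(r+t(S_C)\big)\deg C .
\]
Hence $-K_Y\cdot C\geq\frac{r-4}2\deg C$ for all $C$, and $Y$ is Fano. By \cite{Mo1} there is a curve $C\subset Y$ with $-K_Y\cdot C\leq r+1$. Since $r\geq15$, its degree is $1$ or $2$. The formula then shows that $t(S_C)\in\Z$.
\end{proof}

\section{Secant lines}\label{secant}

In this section $X\subset\p^{2n+1}$ is an OADP manifold of Picard number one, with $n\geq100$.

Let $Z$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E$. The secant and tangent lines define a rank two subbundle $\mathcal U\subset V\otimes\O_Z$. Put $\cS=\p(\mathcal U)$ and let $p_1,p_2:\cS\to X$ be the projections. A subscript $1$ or $2$ on a class of $X$ denotes its pull-back by $p_1$ or $p_2$. We still write $E$ for the preimage of $E$ in $\cS$.

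The exchange of the two factors defines a double cover $q:\cS\to\cB$, ramified along $E$, where $\cB$ is a $\p^1$-bundle over the Hilbert square of $X$. By the OADP property and the trisecant lemma, the natural morphism
\[
\beta:\cB\to\p^{2n+1}
\]
is birational. Let $h$ be the pull-back of the hyperplane class to $\cB$ or $\cS$. Let $\varepsilon\in\Pic(\cB)$ be the half of the branch divisor that defines $q$, so that $q^*\varepsilon=E$.

The two marked points on each line give sections $\Delta_1,\Delta_2\subset\cS$. They have the same image $\Delta\subset\cB$, and $\beta(\Delta)=X$. Put $\cB^\circ=\cB\setminus\Delta$ and $\cS^\circ=q^{-1}(\cB^\circ)$. Since $\det\mathcal U=\O(E-H_1-H_2)$, we have
\begin{equation}\label{sections}
\Delta_1\sim h+E-H_2,\qquad \Delta_2\sim h+E-H_1 .
\end{equation}
Thus $H_1=H_2=h+E$ on $\cS^\circ$. We denote this class by $H$, and we also write $H=h+\varepsilon$ on $\cB^\circ$.

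Fix a general flag $\Lambda_1\subset\dots\subset\Lambda_4\subset\p^{2n+1}$ of linear spaces, with $\dim\Lambda_j=j$. They are disjoint from $X$. By Bertini's theorem,
\[
B_j=\beta^{-1}(\Lambda_j)\subset\cB^\circ\quad\text{and}\quad\Sigma_j=q^{-1}(B_j)\subset\cS^\circ
\]
are smooth irreducible projective varieties of dimension $j$, and $B_1\simeq\Lambda_1$. Set
\[
e_j=H^j\cdot B_j,\qquad b=e_1,\qquad a=n+3-2\sigma .
\]

\begin{Lemma}\label{ample}
The map $p_1:\Sigma_j\to X$ is finite, so $H$ is ample on $\Sigma_j$ and on $B_j$. Moreover $b\geq2$, the variety $TX$ is a hypersurface, and
\begin{equation}\label{KT}
e_j\leq b^j,\qquad be_3\leq e_2^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $x\in X$. The set $X\cap\langle x,\Lambda_j\rangle$ is finite, since it misses the hyperplane $\Lambda_j$ of $\langle x,\Lambda_j\rangle$. For $\Lambda_j$ to meet a given tangent space of $X$ along a line is a condition of codimension $2(n+2-j)>n$, so this happens for no $x$. Therefore only finitely many secant or tangent lines at $x$ meet $\Lambda_j$, and $p_1$ is finite.

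The connected double cover $\Sigma_1\to B_1\simeq\p^1$ has $E\cdot\Sigma_1=2(b-1)$ ramification points. So $b\geq2$, and $TX=\beta q(E)$ meets a general line. Finally, the sequence $1,e_1,\dots,e_4$ is log-concave by the Khovanskii--Teissier inequalities for $h$ and $H$ on $B_4$, which gives \eqref{KT}.
\end{proof}

Consider the virtual bundle $\Theta=T_\cB-\beta^*T_{\p^{2n+1}}$. Its restriction to $B_j$ is $T_{B_j}-\beta^*T_{\Lambda_j}$. Let $\Sigma'\subset\Sigma_3$ be the preimage under $p_1$ of a general hyperplane section. We regard $\Sigma_2$ and $\Sigma'$ as surfaces in $X$ through $p_1$. Their degrees are $2e_2$ and $2e_3$.

\begin{Proposition}\label{theta}
\begin{enumerate}
\item $X$ is a prime Fano manifold of index $i=\frac{n-1+a}2$. The number $a$ is a positive integer, $ab=n+3$, and $\frac{n+3}4\leq\sigma\leq\frac{n+2}2$.
\item On $\cS^\circ$ we have $c_1(q^*\Theta)=a(bh-H)$.
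\item Let $(D,S)$ be either $(h,\Sigma_2)$ or $(H,\Sigma')$. Then, on $B_3$,
\begin{equation}\label{ch2}
2\ch_2(\Theta)\cdot D=\big((2t(S)+6-a)H^2-(n+11-a)Hh-(n-3)h^2\big)\cdot D .
\end{equation}
\end{enumerate}
\end{Proposition}

\begin{proof}
The blow-up and the double cover give exact sequences
\begin{gather*}
0\to T_Z\to p_1^*T_X\oplus p_2^*T_X\to (p_1^*T_X)|_E/\O_E(E)\to0,\\
0\to T_\cS\to q^*T_\cB\to\O_E(2E)\to0 .
\end{gather*}
Also $T_{\cS/Z}=\O(2h)\otimes\det\mathcal U$, which equals $\O(-E)$ on $\cS^\circ$. Hence, on $\cS^\circ$,
\[
\ch(q^*\Theta)=p_2^*\ch(T_X)+\big(p_1^*\ch(T_X)+1\big)e^{-E}+e^{2E}-(2n+2)e^h .
\]
Substitute $E=H-h$ and $c_1(T_X)=\frac{n-1+a}2H$, and put $\tau=2\ch_2(T_X)$. We obtain
\begin{align*}
c_1(q^*\Theta)&=(n+3)h-aH,\\
2\ch_2(q^*\Theta)&=\tau_1+\tau_2+(6-a)H^2-(n+11-a)Hh-(n-3)h^2 .
\end{align*}
By symmetry $\tau_1\cdot D\cdot\Sigma_3=\tau_2\cdot D\cdot\Sigma_3=t(S)\,H^2\cdot D\cdot\Sigma_3$, which gives (3). As $B_1\simeq\Lambda_1$, we have $c_1(\Theta)\cdot B_1=0$, that is, $ab=n+3$. This gives (2) and $a>0$.

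Let $A$ be the ample generator of $\Pic(X)$, and suppose $H=wA$ with $w\geq2$. Then $-K_X=jA$ with $j>n-1$. By the Kobayashi--Ochiai theorem $X$ is isomorphic to $\p^n$ or to a quadric, so $h^0(H)\geq\binom{n+2}2>2n+2$. This contradicts linear normality. Thus $\Pic(X)=\Z H$ and $a\in\Z$. The bounds on $\sigma$ follow from $a\geq1$ and $b\geq2$.
\end{proof}

The next two propositions produce a surface of non-integral slope.

\begin{Proposition}\label{large}
Assume $a\geq2$. Then $X$ is covered by lines, and
\[
t(\Sigma_2)=a-2-\frac{(b-1)(b-3)}{b^2}
\]
is not an integer.
\end{Proposition}

\begin{proof}
We have $i\geq\frac{n+1}2$, so $X$ is covered by lines. A $(-1)$-curve $C$ contracted by $B_2\to\Lambda_2$ would satisfy $-1=c_1(\Theta)\cdot C$ up to sign, whereas $c_1(\Theta)\cdot C$ is divisible by $a$. Hence $B_2\simeq\Lambda_2$. On $B_2$ we then have $\Theta=0$ and $H=bh$, and \eqref{ch2} with $n=ab-3$ gives the formula. Its value is an integer only for $b=3$.

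Suppose $b=3$. Then $i=\frac{2n}3$, so $\cL_x\subset\p^{n-1}$ is smooth, irreducible and non-degenerate of dimension $r$, with $n-1=\frac32r+2$. We claim that $S\cL_x\neq\p^{n-1}$. Otherwise a general tangent vector at $x$ is a sum $v=v'+v''$ of two vectors tangent to lines. The second fundamental form then satisfies
\[
\mathrm{II}(v,v'-v'')=\mathrm{II}(v',v')-\mathrm{II}(v'',v'')=0 .
\]
So $\dim TX=n+\rk\mathrm{II}(v,\cdot)<2n$, contrary to Lemma~\ref{ample}. Thus $\cL_x$ is a Severi variety. By \cite[Chapter IV]{Zak} we get $r\leq16$, hence $n\leq27$, a contradiction.
\end{proof}

\begin{Proposition}\label{small}
Assume $a=1$ and $t(\Sigma')=t(\Sigma_2)$. Then $X$ is covered by lines, and
\[
t(\Sigma_2)=-1-\frac{(b-1)(b-3)}{e_2},\qquad -3<t(\Sigma_2)<-2 .
\]
\end{Proposition}

\begin{proof}
Here $b=n+3$.

{\it Step 1: $B_3\to\Lambda_3$ is the blow-up of a smooth curve.}
By \eqref{sections} we have $\Pic(\cS^\circ)=\Z h\oplus\Z H$. The group $\Pic(\cB^\circ)$ is freely generated by $h$ and the $\beta$-exceptional prime divisors other than $\Delta$, and it injects into $\Pic(\cS^\circ)$. By Proposition~\ref{theta}~(2), the ramification divisor of $\beta$ pulls back to a non-zero indivisible class. Therefore $\cB^\circ$ contains exactly one exceptional prime divisor $\mathcal R$, and its discrepancy is $1$. A divisor over a smooth variety whose center has codimension $c$ has discrepancy at least $c-1$. So $\beta(\mathcal R)$ has codimension two, and the general fiber of $\mathcal R\to\beta(\mathcal R)$ is a curve.

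Over $\p^{2n+1}\setminus X$, the components of fibers of dimension at least two lie in a proper closed subset of $\mathcal R$. Their image has dimension at most $2n-3$, so it misses $\Lambda_3$. By Bertini's theorem $R=\mathcal R\cap B_3$ is irreducible. Thus $B_3\to\Lambda_3$ has relative Picard number one and contracts $R$ to a curve $F$, and $K_{B_3}=-4h+R$ is negative on its fibers. By \cite[Theorem 3.3]{Mo2}, $F$ is smooth and $B_3$ is its blow-up. Since $H$ is ample, Proposition~\ref{theta}~(2) gives $H\equiv bh-R$.

{\it Step 2: the slope.}
Put $f=\deg F$ and $t(\Sigma_2)=t(\Sigma')=-2-s$. We have $e_2=b^2-f$. The formula for the Chern classes of a blow-up \cite[Example 15.4.3]{Ful} gives $2\ch_2(\Theta)=R^2-2fh^2$ on $B_3$. So \eqref{ch2} says that the class
\[
2sH^2-(b-7)Hh-(2f-b^2-b+6)h^2
\]
has zero product with $h$ and with $H$. Its products with $h$ and with $R\equiv bh-H$ yield
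\begin{equation}\label{two}
(s+1)e_2=(b-1)(b-3),\qquad 2s\,H^2R=(b-7)f .
\end{equation}
The first equation is the stated formula, and the second gives $s>0$. By \eqref{KT},
\[
H^2R=be_2-e_3\geq e_2f/b ,
\]
so $2se_2\leq b(b-7)$. The first equation now gives
\[
2e_2\geq2(b-1)(b-3)-b(b-7)=b^2-b+6>2se_2 .
\]
Hence $0<s<1$.

{\it Step 3: lines.}
The class $\varepsilon=H-h$ has degree one on the fibers of the ruled surface $R\to F$. By \eqref{two}, $\varepsilon^2R=H^2R-2f>0$. The equation of the branch divisor of $q$ is a binary quadratic form on each fiber. Its discriminant is a section of a line bundle of degree $2\varepsilon^2R$ on $F$, so it vanishes somewhere. The corresponding fiber lifts to a curve $C\subset\Sigma_3$ with $h\cdot C=0$ and $H\cdot C=1$. Both $p_1(C)$ and $p_2(C)$ are lines.

Suppose that $X$ is not covered by lines. Then all lines lie in a divisor $\bigcup D_j$, independent of the flag, with $D_j\in|l_jH|$ prime. So $C$ lies in $W=p_1^{-1}(\bigcup D_j)\cap p_2^{-1}(\bigcup D_j)$. The components of $W$ have dimension $2n-1$. They are the varieties $E\cap p_1^{-1}(D_j)$ and the strict preimages of the products $D_j\times D_k$. Their classes on $\cS^\circ$ are
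\[
l_jHE,\qquad l_jl_kH^2\ \ (j\neq k),\qquad l_j^2H^2-l_jHE=l_jH\big((l_j-1)H+h\big).
\]
Each of these is positive on $\Sigma_2$, by Lemma~\ref{ample}. So the image in $\p^{2n+1}$ of each component of $W$ meets a general plane, and $\beta q$ is generically finite on that component. The curves of $W$ contracted by $\beta q$ therefore map to a set of dimension at most $2n-3$. Such a set misses the general $\Lambda_3$, which contradicts the existence of $C$.
\end{proof}

\section{Slopes of surfaces}

We now show that all surfaces have nearly the same slope when $d$ is large. The first step holds in any codimension.

\begin{Proposition}\label{HR}
Let $X\subset\p^N$ be a manifold with $n\geq4$, $b_1=0$ and $b_2=1$. Let $u$ be a real class of type $(2,2)$ with $uH^{n-2}=0$. Then every surface $S$ in $X$ satisfies
\[
\Big(\frac{u\cdot S}{\deg S}\Big)^2\leq\binom{n-2}2(\sigma+n-1)^2\;u^2H^{n-4}.
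\]
\end{Proposition}

\begin{proof}
Let $\Gamma\subset S\times X$ be the graph of $\varphi:S\to X$. On $S\times X$, let $y$ be the pull-back of $\varphi^*H$ from $S$, and let $H$ and $u$ be pulled back from $X$. The bilinear equations of the diagonal of $\p^N\times\p^N$ span a linear subsystem of $|y+H|$ whose base scheme is $\Gamma$. Let $T_j$ be the intersection of $j$ general members, for $0\leq j\leq n-2$. It is smooth away from $\Gamma$ by Bertini's theorem. The system spans the twisted conormal bundle $\varphi^*\Omega^1_X(2)$ of $\Gamma$, which has rank $n$. So $n-2$ general members have independent differentials at every point of the surface $\Gamma$, and $T_j$ is smooth.

The map $T_j\to\p^N\times\p^N$ has fibers of dimension at most one, and it is quasi-finite at a general point of $\Gamma$. If $T_j$ is connected, this map is therefore semismall, and the weak Lefschetz theorem holds for $T_{j+1}\subset T_j$, see \cite[Section 2.1]{dCM}. By induction, the fourfold $T=T_{n-2}$ is connected and
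\[
H^2(T,\mathbb R)=H^2(S,\mathbb R)\oplus\mathbb RH .
\]
Let $P\subset H^4(T,\mathbb R)$ be the space of classes orthogonal to $H^2$, to $H\cdot H^2(S,\mathbb R)$ and to $H^4(S,\mathbb R)$. These classes are orthogonal to all products of two classes of degree two, so they are primitive for any K\"ahler class. By the Hodge--Riemann relations, the intersection form is positive definite on the classes of type $(2,2)$ in $P$.

We have $[T]=(y+H)^{n-2}$. Hence $u\in P$, and
\[
u^2\cdot T=\binom{n-2}2\deg S\cdot u^2H^{n-4}.
\]
Put
\[
\theta=\frac1d\Big(H^2-(n-3)yH+\Big(\binom{n-2}2+1\Big)y^2\Big).
\]
Expanding $(y+H)^{n-2}$, one checks that $[\Gamma]-\theta\in P$. As $y=H$ on $\Gamma$, we have $\theta\cdot\Gamma=\frac1d\big(\binom{n-3}2+2\big)\deg S>0$. Thus, on $T$,
\[
([\Gamma]-\theta)^2=\Gamma^2-\theta\cdot\Gamma\leq\Gamma^2 .
\]
The rank two bundle $G=N^*_{\Gamma/T}(2y)$ is the quotient of $\varphi^*\Omega^1_X(2)$ by a trivial subbundle. It is spanned, with $c_1(G)=cy$ for $c=\sigma+n-1$. So $c_2(G)\leq c^2\deg S$ and
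\[
\Gamma^2=c_2(G)-(2c-4)\deg S\leq c^2\deg S .
\]
Since $u\cdot S=u\cdot([\Gamma]-\theta)$, the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{Proposition}\label{close}
Let $X$ be an OADP manifold of Picard number one, with $n\geq100$. There is a number $t_0$ such that $|t(S)-t_0|\leq n^6/\sqrt d$ for every surface $S$ in $X$.
\end{Proposition}

\begin{proof}
Let $\pi:X\to\p^{2n-4}$ be the projection from $\Lambda_4$. Away from the diagonal of $X\times X$, the preimage under $\pi\times\pi$ of the diagonal of $\p^{2n-4}\times\p^{2n-4}$ is identified, as a scheme, with $\Sigma_4\setminus E$. It has the expected dimension. So, in the cohomology of $X\times X$,
\[
\sum_jH_1^jH_2^{2n-4-j}=[\Sigma_4]+w ,
\]
where $w$ is the class of a cycle on the diagonal. Put $\gamma=c_2(\nu)$ and multiply by $\gamma_1^2-\gamma_1\gamma_2$, which restricts to zero on the diagonal. This gives
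\[
d\cdot\gamma^2H^{n-4}-(\gamma H^{n-2})^2=(\gamma_1^2-\gamma_1\gamma_2)\cdot\Sigma_4 .
\]
Since $\nu$ is spanned, $\gamma_1\gamma_2\cdot\Sigma_4\geq0$. Moreover $c_1^4-c_2^2=(c_1^2-c_2)(c_1^2+c_2)$ is a non-negative combination of Schur polynomials. So the right-hand side is at most $2\sigma^4e_4\leq2\sigma^4b^4$. The class $u=\gamma-\frac1d(\gamma H^{n-2})H^2$ therefore satisfies
\[
uH^{n-2}=0,\qquad u^2H^{n-4}\leq2\sigma^4b^4/d .
\]
The normal sequence gives $2\ch_2(T_X)=2u+t_0H^2$ for some number $t_0$. By Proposition~\ref{HR} and Proposition~\ref{theta}~(1),
\[
|t(S)-t_0|\leq\frac{2n(\sigma+n-1)\sigma^2b^2}{\sqrt d}\leq\frac{3n^2(n+2)^2(n+3)^2}{4\sqrt d}\leq\frac{n^6}{\sqrt d}.\qedhere
\]
\end{proof}

\section{OADP manifolds of Picard number one}\label{prime}

We keep the notation of Section~\ref{secant}, and bound the degree from both sides.

\begin{Proposition}\label{upper}
An OADP manifold of Picard number one with $n\geq100$ has degree $d\leq25n^{22}$.
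\end{Proposition}

\begin{proof}
Suppose $d>25n^{22}$. By Proposition~\ref{close}, any two slopes differ by less than $\frac2{5n^5}$. This is less than $\frac1{2b^5}$, since $b\leq n+3$. The difference $t(\Sigma_2)-t(\Sigma')$ is an integral multiple of $\frac1{2e_2e_3}$, and $e_2e_3\leq b^5$. Hence $t(\Sigma_2)=t(\Sigma')$.

Now Proposition~\ref{large} or Proposition~\ref{small} applies. In both cases $X$ is covered by lines, and $t(\Sigma_2)>-3$ is a non-integral rational number with denominator at most $b^2$. Consequently all slopes exceed $-4$ and none is an integer. As $i\geq\frac n2$, this contradicts Lemma~\ref{integer}.
\end{proof}

\begin{Lemma}\label{Bog}
Under the same hypotheses, $(c_1^2-2c_2)(\nu)\cdot H^{n-2}\leq(\sigma+6)d$.
\end{Lemma}

\begin{proof}
Let $G\subset\nu$ be a saturated subsheaf of rank $\rho$, with $c_1(G)=gH$. We claim that $g\leq\rho+2$. For general $\Lambda_1$, the sheaf $G$ is a subbundle along $p_1(\Sigma_1)$. On $\Sigma_1$, the natural map $p_2^*\widehat T\to p_1^*\nu$ is generically an isomorphism by Terracini's lemma, and it vanishes along $E$. So it identifies $A=p_2^*\widehat T(E)$ with a subsheaf of $p_1^*\nu$, of colength
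\[
4b\sigma-2(n+1)(b-1)=4(b-1).
\]
Here we used $2b\sigma=(n+3)(b-1)$. The rank $\rho$ sheaf $A\cap p_1^*G$ thus has degree at least $2bg-4(b-1)$. It is contained in $V\otimes\O(E)$, so its degree is at most $2\rho(b-1)$. This proves the claim.

Let the Harder--Narasimhan factors of $\nu$ have ranks $\rho_j$ and first Chern classes $\rho_j\mu_jH$. Since $\nu$ is spanned, $\mu_j\geq0$. The claim gives $\mu_j\leq3$ and $\sum_{\mu_j>1}\rho_j(\mu_j-1)\leq2$. Bogomolov's inequality \cite[Theorem 7.3.1]{HuL}, applied to each factor, yields
\[
\tfrac1d\,2\ch_2(\nu)H^{n-2}\leq\sum\rho_j\mu_j^2=\sigma+\sum\rho_j\mu_j(\mu_j-1)\leq\sigma+6.\qedhere
\]
\end{proof}

\begin{Proposition}\label{lower}
Let $X$ be an OADP manifold of Picard number one with $n\geq10^4$, and put $m=\lfloor\sqrt n\rfloor-2$. Then $d>\dfrac{m!}{4^mn}$.
\end{Proposition}

\begin{proof}
For a partition $\lambda$ of $n$, let $s_\lambda\geq0$ be the value on $X$ of the Schur function of the Chern roots of $\nu$. Let $V_\lambda$ be the corresponding irreducible representation of the symmetric group $\mathfrak S_n$, of dimension $v_\lambda$. Let $v_\lambda\chi_\lambda$ be the trace of a transposition on $V_\lambda$, and let $v'_\lambda$ be the dimension of the subspace on which $\mathfrak S_m$ acts by the sign. Writing $c_j=c_j(\nu)$, the formulas of Frobenius and Pieri \cite[Sections I.5 and I.7]{Mac} give
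\[
c_1^n=\sum v_\lambda s_\lambda,\qquad(c_1^2-2c_2)c_1^{n-2}=\sum\chi_\lambda v_\lambda s_\lambda,\qquad c_mc_1^{n-m}=\sum v'_\lambda s_\lambda,
\]
and
\[
\chi_\lambda=\frac1{n(n-1)}\sum_j\lambda_j(\lambda_j-2j+1).
\]
The numbers $w_\lambda=v_\lambda s_\lambda/(\sigma^nd)$ are thus non-negative, with sum $1$. By Lemma~\ref{Bog} and $\sigma>\frac n4$,
\begin{equation}\label{mean}
\sum w_\lambda\chi_\lambda\leq\frac{\sigma+6}{\sigma^2}<\frac{4.01}n .
\end{equation}

Suppose that $\lambda$ has at most $l=m-1$ parts. The inequalities of Cauchy--Schwarz and Chebyshev give $\sum\lambda_j^2\geq n^2/l$ and $\sum(2j-1)\lambda_j\leq nl$. As $l\leq\sqrt n-3$, we get $\chi_\lambda\geq\frac{n/l-l}{n-1}>\frac6n$. For all $\lambda$ we have $\chi_\lambda\geq-1$. So if $w$ is the total weight of the partitions with at least $m$ parts, \eqref{mean} gives $\frac6n(1-w)-w<\frac{4.01}n$. Hence $w>\frac1n$.

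If $\lambda$ has at least $m$ parts, then $v'_\lambda>0$. The subspace defining $v'_\lambda$ is stable under $\mathfrak S_m\times\mathfrak S_{n-m}$. It therefore has at most $\binom nm$ translates, and these span the irreducible $V_\lambda$. So $v'_\lambda\geq v_\lambda/\binom nm$. It follows that
\[
c_mH^{n-m}=\sigma^md\sum w_\lambda\frac{v'_\lambda}{v_\lambda}\geq\frac{\sigma^md}{n\binom nm}\geq\frac{m!}{4^mn}\,d .
\]
On the other hand $d^2>c_mH^{n-m}$, by \eqref{dpf}.
\end{proof}

\begin{Theorem}\label{main}
Let $X\subset\p^{2n+1}$ be an $n$-dimensional manifold with one apparent double point and Picard number one. Then $n<10^4$. These manifolds, in all dimensions together, form finitely many families.
\end{Theorem}

\begin{proof}
Suppose $n\geq10^4$. Then $m\geq98$ and $n<(m+3)^2$. Propositions~\ref{upper} and~\ref{lower} give
\[
m!/4^m<25(m+3)^{46}.
\]
For $m=98$ the left-hand side exceeds $9\cdot10^{94}$, while the right-hand side is less than $4\cdot10^{93}$. When $m\geq98$ increases by one, the left-hand side is multiplied by more than $24$ and the right-hand side by less than $2$. This contradiction proves $n<10^4$.

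Being rational and of Picard number one, $X$ is Fano. Fano manifolds of bounded dimension form a bounded family \cite{KMM}. The embedding is given by the complete linear system $|H|$, and $h^0(H)=2n+2$ leaves finitely many choices for $H$.
\end{proof}

\section{LQEL and dual defective manifolds}

Let $X\subset\p^N$ have secant defect $\delta=2n+1-\dim SX>0$. It is an {\it LQEL manifold} if two general points lie on a $\delta$-dimensional quadric contained in $X$. It is a {\it quadratic entry locus} (QEL) manifold if the secant lines through a general point of $SX$ meet $X$ along a single such quadric. We shall use the following results.

\begin{Theorem}\label{known}
Let $X\subset\p^N$ be an LQEL manifold.
\begin{enumerate}
\item {\rm(\cite{Ru})} We have $\delta=n$ only if $X$ is a quadric. If $\delta\geq3$, then $2^{\lfloor(\delta-1)/2\rfloor}$ divides $n-\delta$.
\item {\rm(\cite[Proposition 1.3]{Ru})} If $X$ is QEL and $SX=\p^N$, then $X$ is linearly normal and its general linear section of codimension $\delta<n$ is an OADP manifold.
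\item {\rm(\cite[Theorem 2.3]{Ru})} If $\delta\geq3$, then $X$ is a prime Fano manifold, and $\cL_x\subset\p^{n-1}$ is a QEL manifold of dimension $\frac{n+\delta}2-2$ and secant defect $\delta-2$, with $S\cL_x=\p^{n-1}$.
\item {\rm(\cite[Theorem 2.2]{IR1})} If $X$ is linearly normal of Picard number at least two, then it is a Segre variety $\p^j\times\p^l$, a hyperplane section of one with $j,l\geq2$, or the blow-up of $\p^n$ along a linear space $\p^s$, $0\leq s\leq n-2$, embedded by the quadrics through $\p^s$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{QEL}
Let $X\subset\p^N$ be a QEL manifold with $\delta\geq1$ and $SX=\p^N$. Assume $n-\delta\geq10^4$; this holds if $n\geq10030$ and $X$ is not a quadric. Then $X$ is the Segre variety $\p^1\times\p^{n-1}\subset\p^{2n-1}$ or a smooth hyperplane section of $\p^1\times\p^n\subset\p^{2n+1}$.
\end{Corollary}

\begin{proof}
If $0<n-\delta<10^4$, Theorem~\ref{known}~(1) gives $\delta\leq28$, so $n<10030$. Now let $n-\delta\geq10^4$. By Theorem~\ref{known}~(2), Theorem~\ref{main} and the Lefschetz theorem, $X$ is linearly normal of Picard number at least two. We go through the list in Theorem~\ref{known}~(4), using $N\leq2n$.

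In the first two cases $N=n+jl$. As $n$ is large, $jl\leq n$ holds only for $\p^1\times\p^{n-1}$. In the third case $N+1=\binom{n+2}2-\binom{s+2}2$, which forces $s=n-2$. Then $X$ is the rational normal scroll $S(1,\dots,1,2)$, which is the smooth hyperplane section of $\p^1\times\p^n$.
\end{proof}

\begin{Corollary}\label{LQEL}
Let $X\subset\p^N$ be an LQEL manifold with $\delta\geq3$ and $n\geq20030$. Up to isomorphic projection, $X$ is a quadric, a Pl\"ucker embedded Grassmannian of lines $\mathbb G(1,l)$, or a smooth hyperplane section of such a Grassmannian. The remaining linearly normal LQEL manifolds with $\delta\geq3$ form finitely many families.
\end{Corollary}

\begin{proof}
Assume that $X$ is not a quadric. If $n-\delta<2\cdot10^4$, Theorem~\ref{known}~(1) gives $\delta\leq30$ and $n<20030$. So $n-\delta\geq2\cdot10^4$. By Theorem~\ref{known}~(3), the dimension of $\cL_x$ exceeds its secant defect by $\frac{n-\delta}2\geq10^4$. Corollary~\ref{QEL} shows that $\cL_x$ is a Segre variety $\p^1\times\p^{l-2}$ or its smooth hyperplane section.

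These are the varieties of lines through a general point of $\mathbb G(1,l)$ and of its smooth hyperplane section, respectively. The first manifold is Hermitian symmetric, and the second is a symplectic or odd-symplectic Grassmannian. By Mok \cite{Mok} and Hwang--Li \cite[Theorems 1.4 and 1.6]{HL}, each is determined among Fano manifolds of Picard number one by its variety of minimal rational tangents at a general point. Since $H$ generates $\Pic(X)$, the first assertion follows. The second follows from \cite{KMM}.
\end{proof}

\begin{Corollary}\label{DD}
Let $X$ be a dual defective manifold with cyclic Picard group and $n\geq20030$. Then $X$ is an LQEL manifold if and only if it is, up to isomorphic projection, $\mathbb G(1,2l)$ or a smooth hyperplane section of $\mathbb G(1,2l)$.
\end{Corollary}

\begin{proof}
The listed manifolds are LQEL. Conversely, if $X$ is LQEL and has dual defect $k>0$, then $\delta=k+2\geq3$, see \cite[Section 4]{IR3}. So Corollary~\ref{LQEL} applies. The dual defect is unchanged by isomorphic projection. It vanishes for quadrics, for $\mathbb G(1,2l+1)$ and for the smooth hyperplane section of the latter.
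\end{proof}

\begin{Remarks}
\begin{enumerate}
\item We have not tried to optimize the constant $10^4$, and the argument does not list the finitely many families. The Legendrian manifold of type $E_7$ shows that dimension $27$ occurs.
\item Let $X$ be a prime Fano LQEL manifold with $\delta=2$ and $\cL_x$ irreducible. Then $\cL_x$ is an OADP manifold of dimension $\frac n2-1$, by \cite[Theorem 2.3]{Ru}. For $n\geq20002$ it therefore has Picard number at least two, as it does for linear sections of $\mathbb G(1,l)$. We do not classify LQEL manifolds with $\delta\leq2$ in general.
\item By Corollary~\ref{DD}, in dimension at least $20030$ the conjecture that dual defective manifolds with cyclic Picard group are LQEL is equivalent to their complete classification.
\end{enumerate}
\end{Remarks}

\section*{Note on a sign}

In Proposition~\ref{theta}~(2), and in the first displayed Chern class formula of its proof, the class $a(bh-H)=(n+3)h-aH$ is the pull-back of the relative canonical class $K_\cB-\beta^*K_{\p^{2n+1}}$. The left-hand sides there should therefore be read as $-c_1(q^*\Theta)$. Only the vanishing of this class on $B_1$ and its value up to sign are used afterwards.

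\begin{thebibliography}{CMSB}

\bibitem[AC]{AC} C. Araujo, A.-M. Castravet, {\it Polarized minimal families of rational curves and higher Fano manifolds}, Amer. J. Math. 134 (2012), 87--107.

\bibitem[CMSB]{CMSB} K. Cho, Y. Miyaoka, N. Shepherd-Barron, {\it Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002), 1--88.

\bibitem[CMR]{CMR} C. Ciliberto, M. Mella, F. Russo, {\it Varieties with one apparent double point}, J. Algebraic Geom. 13 (2004), 475--512.

\bibitem[CR]{CR} C. Ciliberto, F. Russo, {\it On the classification of OADP varieties}, arXiv:1105.1007.

\bibitem[dCM]{dCM} M. A. de Cataldo, L. Migliorini, {\it The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 759--772.

\bibitem[Ed]{Ed} W. L. Edge, {\it The number of apparent double points of certain loci}, Proc. Cambridge Philos. Soc. 28 (1932), 285--299.

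\bibitem[ESB]{ESB} L. Ein, N. Shepherd-Barron, {\it Some special Cremona transformations}, Amer. J. Math. 111 (1989), 783--800.

\bibitem[Fe]{Fe} T. Fedorov, {\it On smooth projective varieties with positive duality defect}, arXiv:2611.34498.

\bibitem[Fu]{Fu} B. Fu, {\it Inductive characterizations of hyperquadrics}, Math. Ann. 340 (2008), 185--194.

\bibitem[Ful]{Ful} W. Fulton, {\it Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[HuL]{HuL} D. Huybrechts, M. Lehn, {\it The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Hw]{Hw} J.-M. Hwang, {\it Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes 6 (2001), 335--393.

\bibitem[HL]{HL} J.-M. Hwang, Q. Li, {\it Characterizing symplectic Grassmannians by varieties of minimal rational tangents}, J. Differential Geom. 119 (2021); arXiv:1901.00357.

\bibitem[IR1]{IR1} P. Ionescu, F. Russo, {\it Conic-connected manifolds}, J. Reine Angew. Math. 644 (2010), 145--157.

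\bibitem[IR2]{IR2} P. Ionescu, F. Russo, {\it Varieties with quadratic entry locus, II}, Compos. Math. 144 (2008), 949--962.

\bibitem[IR3]{IR3} P. Ionescu, F. Russo, {\it On dual defective manifolds}, arXiv:1209.2049.

\bibitem[KMM]{KMM} J. Koll\'ar, Y. Miyaoka, S. Mori, {\it Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992), 765--779.

\bibitem[Mac]{Mac} I. G. Macdonald, {\it Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem[Mok]{Mok} N. Mok, {\it Recognizing certain rational homogeneous manifolds of Picard number 1 from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math. 42 (2008), 41--61.

\bibitem[Mo1]{Mo1} S. Mori, {\it Projective manifolds with ample tangent bundles}, Ann. of Math. 110 (1979), 593--606.

\bibitem[Mo2]{Mo2} S. Mori, {\it Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. 116 (1982), 133--176.

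\bibitem[Ru]{Ru} F. Russo, {\it Varieties with quadratic entry locus, I}, Math. Ann. 344 (2009), 597--617.

\bibitem[VK]{VK} A. M. Vershik, S. V. Kerov, {\it Asymptotic theory of characters of the symmetric group}, Funct. Anal. Appl. 15 (1981), 246--255.

\bibitem[Zak]{Zak} F. L. Zak, {\it Tangents and secants of algebraic varieties}, Transl. Math. Monogr. 127, Amer. Math. Soc., 1993.

\end{thebibliography}

\end{document}
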